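\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\J{\mathcal J}
\def\G{\mathcal G}
\def\A{\mathcal A}
\def\Nn{\mathcal N}
\def\Err{\mathrm{Err}}
\def\dist{\mathrm{dist}}
\def\II{\mathrm{I\!I}}
\def\cc{\mathsf c}
\def\ww{\mathsf w}
\numberwithin{equation}{section}

\title[Infinitely many minimal hypersurfaces of bounded area]{Infinitely many minimal hypersurfaces of bounded area in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold with positive Ricci curvature and dimension between four and seven contains infinitely many smooth, closed, embedded minimal hypersurfaces of area less than twice its first min-max width. No genericity or symmetry is assumed. The proof doubles a min-max hypersurface, which may be degenerate, by means of a min-max argument over the positions of the necks.
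\end{abstract}

\maketitle

\section{Introduction}

Problem 88 in Yau's list \cite{yau} asks whether every closed Riemannian three-manifold contains infinitely many closed minimal surfaces. Marques and Neves \cite{mn} answered it for positive Ricci curvature, in all dimensions $3\le n+1\le 7$, by applying min-max theory to the widths $\omega_p(M)$. Irie, Marques and Neves \cite{imn} then treated generic metrics, and Song \cite{song} treated all metrics. These proofs use widths that tend to infinity. They do not decide whether infinitely many minimal hypersurfaces can be found below a fixed area.

A second route to Yau's problem was proposed by Kapouleas \cite{kap} and is discussed in the introduction of \cite{mn}. One takes two nearby copies of an unstable minimal surface and joins them by many small catenoidal necks. The resulting \emph{doublings} have bounded area. They were first constructed in symmetric situations \cite{ky}, and Kapouleas and McGrath \cite{km} developed a general theory for surfaces. Chu and Stern \cite{cs} related this theory to a Coulomb energy and doubled every two-sided index one surface in a generic three-manifold. By a different method, Chu \cite{chu} found minimal surfaces of every genus and bounded area in any three-sphere of positive Ricci curvature. In higher dimensions, Kapouleas and Zou \cite{kz} doubled the equator of the round $S^4$ using its symmetries. We know of no bounded-area theorem in the literature for a general class of metrics in dimension four or more, even a generic one.

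We prove such a theorem for all metrics of positive Ricci curvature.

\subsection{Main Theorem}\label{main}
{\em Let $(M^{n+1},g)$ be a closed connected Riemannian manifold of positive Ricci curvature, $4\le n+1\le 7$. Then $M$ contains infinitely many connected, closed, smooth, embedded minimal hypersurfaces of area less than $2\omega_1(M)$.

More precisely, there is a minimal hypersurface $\Sigma$ of area $\omega_1(M)$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\Sigma$ is a smooth limit of distinct minimal hypersurfaces of area $\omega_1(M)$;
\item[(ii)] for every large $k$ there is an embedded minimal doubling $S_k$ of $\Sigma$ with $k$ necks. It satisfies $b_1(S_k)\ge k-1$ and
$$|S_k|=2\omega_1(M)-(c+o(1))k^{-\frac2{n-2}},\qquad c>0.$$
\end{itemize}}

\subsection{Corollary}{\em If such a manifold has only finitely many minimal hypersurfaces of area $\omega_1(M)$, or if its metric is bumpy, then it contains embedded minimal hypersurfaces of infinitely many diffeomorphism types with area less than $2\omega_1(M)$.}

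\medskip

The Main Theorem follows from a local result that holds in every dimension $n\ge3$. Let $\Sigma^n$ be a closed, connected, two-sided, embedded minimal hypersurface. Put
$$q=|\II|^2+\mathrm{Ric}(\nu,\nu),\qquad \J=-\Delta-q,\qquad K=\ker\J.$$
For small $z\in K$ there is a unique small function $u_z$, with $u_z-z\perp K$, such that the first variation of area at the normal graph $\Sigma_z$ of $u_z$ vanishes on $K^\perp$. Set $f(z)=|\Sigma_z|$. The critical points of $f$ give minimal hypersurfaces.

\subsection{Definition} We say that $\Sigma$ is of \emph{minimum type} if $K=0$ or if $0$ is a strict local minimum of $f$.

\medskip
No rate of growth is required, so $f$ may be flat to infinite order at $0$.

\subsection{Doubling Theorem}\label{doubling}
{\em Let $n\ge3$, and let $\Sigma^n$ be of minimum type with $q>0$. For every large $k$ there is a closed, connected, smooth, embedded minimal hypersurface $S_k$ made of two graphs over $\Sigma$ joined by $k$ approximately catenoidal necks. As $k\to\infty$, the $S_k$ converge to $2\Sigma$ as varifolds, the necks become distributed with density $q/Q$, where $Q=\int_\Sigma q$, and
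$$|S_k|=2|\Sigma|-\Big(\frac{n-2}{n}+o(1)\Big)Qh^2.$$
Here $h=C_n(Q/k)^{\frac1{n-2}}$, with $C_n$ given by \eqref{scales}.}

\subsection{Remark} The proof uses $n\geq 3$ in several places and does not cover three-manifolds. The bound $n+1\le7$ is used only to obtain a smooth $\Sigma$.

\subsection{Overview of the proof}
To leading order the necks are electric charges on $\Sigma$, and half the distance between the two sheets is their potential. This is the point of view of \cite{km,cs}, and the density $q/Q$ appears for surfaces in \cite{cs}. Section \ref{model} sets up the electrostatic model. Sections \ref{necks} and \ref{reduction} reduce the minimal surface equation to a finite-dimensional problem for separated configurations. The reduced area differs from the model by an error whose derivatives in any bounded number of positions are small.

The reduced area tends to be maximal in the positions and minimal in $z$, so we need a saddle point. The difficulty is that the Coulomb energy can have critical points at which the charges are too close together for gluing. In Section \ref{minmax} we extend the reduced area to all configurations and apply min-max to families whose dimension does not depend on $k$. As in \cite{ls,mnindex}, this bounds the number of directions in which the function can be increased at the critical point.

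Section \ref{separation} shows that this bound forces the charges apart. By Earnshaw's principle \cite{earnshaw}, each close pair of charges gives such a direction, so close pairs occur in boundedly many small clusters. Dilating the clusters then shows that no pair is too close. The theorems are proved in Sections \ref{proofdoubling} and \ref{proofmain}.

\section{The electrostatic model}\label{model}

Until the end of Section \ref{proofdoubling}, $\Sigma$ is as in the Doubling Theorem.

\subsection{Basic notation}
Let $\varpi=|S^{n-1}|$. The catenoid of waist $a$ in $\R^n\times\R$ is $\{t=\pm a\,\cc(|\xi|/a)\}$, where
$$\cc(r)=\int_1^r(s^{2n-2}-1)^{-1/2}ds,\qquad \cc_\infty=\cc(\infty)<\infty.$$
Given a large integer $k$, define
\begin{equation}\label{scales}
\begin{gathered}
\tau=\Big(\frac{\cc_\infty Q}{\varpi k}\Big)^{\frac1{n-2}},\qquad h=\cc_\infty\tau,\qquad b=\varpi\tau^{n-1},\\
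d=k^{-1/n},\qquad \rho=d\exp(-|\log\tau|^{1/2}),\qquad e=\tau^{1-1/n}.
\end{gathered}
\end{equation}
The numbers $\tau,h,b,d$ will be the waist, half-height, flux and spacing of the necks. Note that $kb=Qh$.

Constants $C,c>0$ are independent of $k$. We write $X\lesssim Y$, or $X=O^*(Y)$, if $|X|\le C_\varepsilon\tau^{-\varepsilon}Y$ for every $\varepsilon>0$. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Then
\begin{equation}\label{relations}
\begin{gathered}
\rho\approx d\approx\tau^{1-2/n},\qquad b\rho^{-n}\approx\tau,\qquad \tau+\rho^2\lesssim e,\\
(\tau/\rho)^{n-1}\approx\tau\rho\approx e^2,\qquad be^3\approx\tau^{1/n}b^2\rho^{2-n}.
\end{gathered}
\end{equation}

We only use those $z$ in a fixed small ball for which $f(z)-f(0)\le h^2$. Since $\Sigma$ is of minimum type, they tend to $0$ as $k\to\infty$. Since $f\geq f(0)$, they satisfy $|\nabla f(z)|\le C(f(z)-f(0))^{1/2}\le C\tau$.

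We identify $\Sigma_z$ with $\Sigma$. Distances, integrals and the operator $\J$ refer to $\Sigma_z$, and graphs are taken in Fermi coordinates $(p,t)$ about $\Sigma_z$. The area of the graph of $u$ is
\begin{equation}\label{area}
\A(u)=\int 1+H_zu+\tfrac12|\nabla u|^2-\tfrac12q_zu^2+O\big(|u|^3+|u||\nabla u|^2+|\nabla u|^4\big),
\end{equation}
and $\J=-\Delta-q_z$, where $q_z\to q$. By the definition of $u_z$, the function $H_z$ lies in $K_z=\theta_zK$ for a smooth function $\theta_z\to1$. Moreover $|H_z|\le C\tau$.

We will use the following consequence of the Landau--Kolmogorov inequality.

\subsection{Lemma}\label{interp}
{\em Let $\Psi$ be a smooth map, depending on $\tau$, from the unit ball of a Banach space to a Banach space. Suppose that $\|\Psi\|\lesssim\tau^a$, and that $\|D^j\Psi\|\lesssim\tau^{-N}$ for each $j$, with $N$ independent of $j$. Then $\|D^j\Psi\|\lesssim\tau^a$ on the ball of radius $1/2$ for each $j$. If the domain is a fixed finite-dimensional box, the conclusion holds on the whole box.}

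\begin{proof}
We may assume $a\geq -N$. Interpolation between orders $0$ and $i$ gives $\|D^j\Psi\|\lesssim\tau^{a-(a+N)j/i}$, and $i$ is arbitrary.
\end{proof}

\subsection{Charges}
Let $E$ be the span of the eigenfunctions of the Jacobi operator of $\Sigma$ with nonpositive eigenvalue. Let $\Pi$ be the $L^2$ projection onto $E$. Fix $\Lambda$ so that $\J+\Lambda\Pi$ is coercive on $H^1$, and call its inverse $\G$.

For $p\in\Sigma$, the value at $p$ of a solution of $\J\phi=0$ in $B_r(p)$ is the integral of $\phi$ against a positive measure on $\partial B_r(p)$. Average these measures over $r/\rho\in(1/4,1/2)$ with a fixed bump function that is positive on this interval. The result is a smooth density $m_p\ge0$ such that
\begin{equation}\label{meanvalue}
\langle m_p,\phi\rangle=\phi(p)\quad\text{whenever }\J\phi=0\text{ in }B_{\rho/2}(p).
\end{equation}
In normal coordinates, $\rho^nm_p(\rho\,\cdot)$ depends smoothly on $p$ and $\rho\geq0$. It equals $m^0+O(\rho^2)$ for a fixed radial probability density $m^0$.

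Put $m^0_\rho=\rho^{-n}m^0(\cdot/\rho)$, and let $G_0$ be the decaying radial solution of $-\Delta G_0=m^0_\rho*m^0_\rho$ in $\R^n$. With $\bar r=\max(r,\rho)$ we have $G_0'\le0$ and
\begin{equation}\label{G0}
-G_0'\ge c\bar r^{1-n}\ \text{ for }r\ge\rho/20,\qquad -\Delta G_0\ge c\rho^{-n}\ \text{ for }r\le\rho/10.
\end{equation}

\subsection{Lemma}\label{kernel}
{\em Let $G(p,p')=\langle m_p,\G m_{p'}\rangle$ and $r=\dist(p,p')$.
\begin{itemize}
\item[(i)] We have $|\nabla^jG|\le C\bar r^{2-n-j}$ for $j\le2$. For $r$ less than a fixed radius, $|\nabla^j(G-G_0(r))|\le C\bar r^{3-n-j}$ for $j=1,2$.
\item[(ii)] If $r\ge2\rho$, then $-\Delta_pG\ge-C$.
\end{itemize}}

\begin{proof}
The kernel of $\G$ is the Newtonian kernel of $r$ plus a remainder whose derivatives of order $j$ are $O(r^{3-n-j})$. Together with the expansion of $m_p$, this gives (i). It also shows that the kernel is bounded below.

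For (ii) let $\phi=\G m_{p'}\ge-C$. In $B_\rho(p)$ we have $\J\phi=-\Lambda\Pi\phi$, and the right side is bounded in every $C^j$. Subtract a uniformly smooth local solution of this equation and apply \eqref{meanvalue}. This shows that $G(\cdot,p')-\phi$ is bounded in $C^2$ near $p$. Hence $-\Delta_pG=q_z\phi+O(1)\ge-C$.
\end{proof}

\subsection{The energy of a neck}
For $\zeta$ comparable to $h$, let $a$ be the solution of $a\,\cc(\rho/a)=\zeta$ that is comparable to $\tau$. Let $2\Nn(\zeta)$ be the area of the catenoid of waist $a$ over the Euclidean ball $B_\rho$, minus $2|B_\rho|$. By the first variation formula,
$$\Nn'(\zeta)=\varpi a^{n-1}=:\beta(\zeta).$$
Since $\rho/\tau\to\infty$, we have $\Nn(hV)/(bh)\to V^n/n$ smoothly for $V\in[1/2,2]$.

Let $\gamma=\langle m^0_\rho,(-\Delta)^{-1}m^0_\rho\rangle=c\rho^{2-n}$, where the inverse has Dirichlet conditions on $B_\rho$. Since $\gamma\beta'\to0$, the relation
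$$\tilde W(\zeta-\gamma\beta(\zeta))=\Nn(\zeta)-\tfrac12\gamma\beta(\zeta)^2$$
defines a convex function $\tilde W$. Differentiation shows that
\begin{equation}\label{legendre}
t\mapsto\tfrac12\gamma t^2+\tilde W(\zeta-\gamma t)\ \text{ has minimum }\Nn(\zeta),\text{ attained at }t=\beta(\zeta).
\end{equation}

Fix a small $\delta>0$. Define $W:\R\to\R$ to agree with $\tilde W$ for $|\zeta/h-1|\le4\delta$, and to have second derivative $\tilde W''$ times a fixed cutoff supported in $|\zeta/h-1|<5\delta$. Then
$$b/2\le W'\le2b,\qquad 0\le W''\le Cb/h.$$
Moreover $W(hV)/(bh)$ converges locally smoothly to a convex function $\ww(V)$ that equals $V^n/n$ for $|V-1|\le4\delta$.

\subsection{The model}
Let $y_0$ be the value of $\Pi1$ for $z=0$. Consider points $x=(x_j)$ of $\Sigma$, at most $k$ in number, weights $s_j\in[0,1]$, and $y\in E$ with $|y-y_0|\le1$. Write $m_j=m_{x_j}$ and define
\begin{equation}\label{F0}
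F_0(x,s,y,z)=\min_{v\in H^1}\Big\{\tfrac12\langle\J v,v\rangle+\tfrac\Lambda2|\Pi v-hy|^2+\sum_js_jW(\langle m_j,v\rangle)\Big\}.
\end{equation}
The functional is uniformly convex, so $F_0$ is smooth. We call its minimizer $v_0$. The second term is there only to give convexity, and it vanishes when $y$ is critical.

\section{Catenoidal necks}\label{necks}

Fix $\alpha\in(0,1)$. Let $|\cdot|_j$ be the scale invariant $C^{j,\alpha}$ norm at scale $\rho$, and put
$$\|\phi\|=\sup|\phi|+|\nabla\phi|_1.$$
For a pair $w=(u_+,u_-)$ we write
$$u=\tfrac12(u_++u_-),\qquad v=\tfrac12(u_+-u_-),\qquad \A(w)=\A(u_+)+\A(u_-).$$

Let $B=B_\rho(p)$, with normal coordinates $\xi$. Fix any quantity $\omega\lesssim1$, and consider pairs $w$ on $B$ with $\|w\|\le\omega\tau$. Let $v^\flat$ be the value at $p$ of the solution of $\J\phi=0$ that agrees with $v$ on $\partial B$.

We fill in the boundary values of $w$ in three ways. The first is the small pair $w^0$ of minimal graphs. The second is the small critical point $\hat w$ of
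$$\mathcal V_p(w)=\tfrac12\A_B(w)+W(\langle m_p,v\rangle).$$
Both exist, are unique, and have norm $\lesssim\tau$, because on $B$ their equations are small perturbations of the Laplace equation.

The third filling is a neck. To fix its center, let $Z(\xi)=\chi_0(|\xi|/\tau)\,\xi/\tau$, where $\chi_0\ge0$ is a fixed cutoff equal to $1$ on $[0,3]$. For a neck enclosing the region $\Omega$ between its sheets we impose
\begin{equation}\label{pin}
\int_\Omega Z=0.
\end{equation}
Critical points of area under this constraint have mean curvature $\lambda\cdot Z$ for some $\lambda\in\R^n$.

Let $\chi$ be a cutoff equal to $1$ on $[1-\delta,1+\delta]$ and supported in $(1-2\delta,1+2\delta)$.

\subsection{Proposition}\label{neck}
{\em If $|v^\flat/h-1|<3\delta$, there is an embedded hypersurface $C(w)$ that has the same boundary as the graphs of $w$ and is critical for area under \eqref{pin}. It depends smoothly on $p$, $z$ and $w|_{\partial B}$. After dilation by $1/\tau$ it is close to a catenoid with axis $\{\xi=0\}$. The function
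$$N_p(w)=\chi(v^\flat/h)\big(\tfrac12|C(w)|-\mathcal V_p(\hat w)\big),$$
extended by zero, has differential $\phi\mapsto\int_{\partial B}T_+\phi_++T_-\phi_-$, and
\begin{equation}\label{neckbounds}
|N_p|\lesssim\tau^ne^2,\qquad|T_\pm|_1\lesssim e^3,\qquad\Big|\int_{\partial B}T_\pm\Big|\lesssim\tau^{n-1}e^2.
\end{equation}
The same bounds hold for derivatives of any fixed order with respect to $w/\tau$ and $p$, with $w$ written in normal coordinates.}

\begin{proof}
By the \emph{flux} of a graph we mean the density on $\partial B$ that gives the derivative of its area with respect to its boundary values. Put $\beta=\beta(v^\flat)$.

\smallskip\noindent\emph{Step 1: the graphical fillings.}
The nonlinear part of the equation for $w^0$ has the form $\mathrm{div}X+Y$ with $|X|_1+|Y|_0\lesssim\tau^2$. The term $H_z$ cancels in the equation for $v^0$. So $v^0$ differs from the solution of $\J\phi=0$ with the same boundary values by $O^*(\tau^2\rho)$. By \eqref{meanvalue} and \eqref{relations},
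\begin{equation}\label{gap}
v^0(p)=v^\flat+O^*(\tau e^2),\qquad\langle m_p,v^0\rangle=v^\flat+O^*(\tau e^2).
\end{equation}

Let $\psi_p$ solve $\J\psi_p=m_p$ in $B$ with zero boundary values. It agrees with its Euclidean counterpart up to a relative error $O(\rho^2)$. The second variation of area near $w^0$ agrees with $\J$ up to a relative error $O^*(\tau)$. Hence \eqref{legendre} gives $\hat w-w^0=(-\beta\psi_p,\beta\psi_p)$, up to a relative error $O^*(e)$ in $|\cdot|_2$. Since $eb^2\gamma\lesssim\tau^ne^2$, we obtain
\begin{equation}\label{virtual}
\begin{aligned}
\mathcal V_p(\hat w)-\tfrac12\A_B(w^0)&=\Nn(v^\flat)+O^*(\tau^ne^2),\\
\mathrm{flux}_\pm(\hat w)-\mathrm{flux}_\pm(w^0)&=\pm\frac{\beta}{\varpi\rho^{n-1}}\big(1+O^*(e)\big)\quad\text{in }|\cdot|_1.
\end{aligned}
\end{equation}
We will prove the same two formulas with $\frac12|C(w)|$ and the flux of $C(w)$ on the left.

\smallskip\noindent\emph{Step 2: an approximate neck.}
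Define $a$ by $a\,\cc(\rho/a)=v^0(p)$ and dilate by $1/a$. Put $R=\rho/a$ and $r=|\xi|$. Then $\tau^2R^2\lesssim e$ and $\tau^2R\approx e^2$. For $|t|\lesssim1$ the horizontal part of the metric is
\begin{equation}\label{metric}
\delta_{ij}-2at\,\II_{ij}(p)+O^*(\tau^2(1+r)^2),
\end{equation}
with the corresponding bounds on derivatives. Also $|\mathrm{tr}\,\II|\le C\tau$.

The minimal graphs become functions $U_\pm$ with $|\nabla U_\pm|\lesssim\tau$ and $|\nabla^2U_\pm|\lesssim\tau/R$. Their equation gives $|\Delta U_\pm|\lesssim\tau^2$ for the Euclidean Laplacian. Put $\tilde U_\pm=U_\pm-U_\pm(0)$. Then
\begin{equation}\label{means}
\text{the spherical mean of $\tilde U_\pm$ has derivative }O^*(\tau^2r).
\end{equation}

Let $\mathcal C_R$ be the part of the unit catenoid where $r\le R$, centered at height $\frac12(U_+(0)+U_-(0))$. Displace it vertically by $\tilde U_+$ on the upper end and by $\tilde U_-$ on the lower end. In $\{r\le2\}$, interpolate with a fixed rotationally invariant cutoff. The resulting hypersurface $C'$ has the required boundary. For $r\ge2$ it consists of the graphs of $U_\pm\pm\psi$, where
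$$\psi=\cc(r)-\cc(R),\qquad|\nabla^j\psi|\le Cr^{2-n-j}.$$

On these graphs, write the minimal surface operator in nondivergence form. Subtract the equation of $U_\pm$ and the Euclidean equation of $\psi$. By \eqref{metric}, what remains is
$$\lesssim(\tau+\tau^2r^2)r^{-n}+\frac\tau R\big(\tau r^{2-n}+r^{2-2n}\big)\lesssim er^{-n}.$$
In $\{r\le2\}$ the mean curvature is $O^*(\tau)$. So is the rescaled integral in \eqref{pin}, because it vanishes for the catenoid.

\smallskip\noindent\emph{Step 3: the exact neck.}
Perturb $C'$ along a fixed transverse vector field that is vertical for $r\ge2$. Let $\phi$ be the normal component of the perturbation on $\mathcal C_R$, with $\phi=0$ on the boundary. Measure $\phi$ in $C^{2,\alpha}$ with weight $r^{2-n}$, and the mean curvature in $C^{0,\alpha}$ with weight $r^{-n}$.

By the computation in Step 2, the linearized problem differs from the one on the Euclidean catenoid by an operator of norm $\lesssim e$. The higher derivatives of the nonlinear operator are $\lesssim1$. By Lemma \ref{catenoid}, the Euclidean problem has an inverse of norm $\lesssim1$. The contraction principle gives a solution $(\phi,\lambda)$ of norm $\lesssim e$, which defines $C(w)$. It is embedded because $|\tilde U_\pm|\lesssim\tau R$, which tends to zero like a power of $\tau$.

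At $r=R$ we have $\psi'=R^{1-n}(1+O(R^{2-2n}))$ and $|\nabla\phi|\lesssim eR^{1-n}$. This gives the flux formula in \eqref{virtual} for $C(w)$.

\smallskip\noindent\emph{Step 4: the area.}
Along the linear path from $C'$ to $C(w)$, the mean curvature is $O^*(er^{-n})$ and the velocity is $O^*(er^{2-n})$. The two areas therefore differ by $O^*(e^2)$.

We compare $C'$ with the graphs of $U_\pm$. For $r\ge2$, expand the area integrand about $U_\pm$. The term linear in $\psi$ integrates to a boundary term on $\{r=2\}$, because $U_\pm$ is minimal and $\psi(R)=0$. By \eqref{metric}, the Taylor remainder is the sum of:
\begin{itemize}
\item the Euclidean term $\sqrt{1+|\nabla\psi|^2}-1$;
\item a term linear in $a\II(p)$, with coefficient $O^*(r^{3-2n})$;
\item a term linear in $\nabla\tilde U_\pm$, with coefficient $O(r^{3-3n})$;
\item an error $O^*(\tau^2r^{4-2n})$, whose integral is $\lesssim\tau^2R\approx e^2$.
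\end{itemize}
In the same way, the region $\{r\le2\}$ and the boundary term contribute their Euclidean values, terms linear in $a\II(p)$ and $\tilde U_\pm$, and an error $O^*(\tau^2)$.

After integration, all the linear terms are rotationally invariant functionals. So they depend only on $a\,\mathrm{tr}\,\II(p)=O(\tau^2)$ and on the spherical means of $\tilde U_\pm$. By \eqref{means} they are $O^*(\tau^2)$. Scaling back,
$$|C(w)|-\A_B(w^0)=2\Nn(v^0(p))+O^*(\tau^ne^2).$$
With \eqref{gap} and \eqref{virtual}, this proves the first bound in \eqref{neckbounds}.

The derivative of a critical value with respect to the boundary data is given by the flux. Thus $T_\pm$ is $\chi/2$ times the difference between the fluxes of $C(w)$ and $\hat w$, plus a term $O^*(\tau^{n-1}e^2\rho^{1-n})$ coming from $\chi'$. The second bound follows from \eqref{relations}.

\smallskip\noindent\emph{Step 5: derivatives.}
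Near given data, keep $a$ and the constants subtracted from $U_\pm$ fixed. The equation in Step 3 then has derivatives $\lesssim1$ of every order in $(\phi,\lambda,w/\tau,p)$, and its linearization has an inverse $\lesssim1$. By local uniqueness its solution is still $C(w)$. The same considerations apply to $\hat w$. So all derivatives of $N_p$ and $T_\pm$ are $\lesssim\tau^{-N}$, with $N$ independent of the order.

Now run the argument with $2\omega$ in place of $\omega$ and apply Lemma \ref{interp}. This extends the first two bounds to all derivatives. Differentiating $N_p$ in the direction of constants gives the third bound and its derivatives.
\end{proof}

\section{Reduction to finite dimensions}\label{reduction}

In this section the points $x_j$ are at mutual distance at least $4\rho$. Put $B_j=B_\rho(x_j)$ and $N_j=N_{x_j}$.

We use continuous functions that are $C^{2,\alpha}$ on each $\bar B_j$ and on the closure of the complement of the balls. The norm $\|\cdot\|$ is taken piecewise. Sources are distributions $\mathrm{div}X+Y$, normed by the infimum of the piecewise norms $|X|_1+|Y|_0$. Densities $T_j$ on the spheres $\partial B_j$ form a source of norm at most
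\begin{equation}\label{layer}
C\max_j\Big(|T_j|_1+\rho^{-n}\Big|\int T_j\Big|\Big).
\end{equation}
To see this, solve a Neumann problem in each $B_j$ and extend the gradient of the solution by zero.

\subsection{Lemma}\label{linear}
{\em The following operators have inverses of norm $\lesssim1$:
\begin{itemize}
\item[(i)] $\J$, from $K_z^\perp$ to the space of sources modulo $K_z$;
\item[(ii)] $\J+\Lambda\Pi+\sum_j\kappa_j\langle m_j,\cdot\rangle m_j$, for $0\le\kappa_j\le Cb/h$.
\end{itemize}}

\begin{proof}
Both are uniformly invertible from $H^1$ to $H^{-1}$. The $m_j$ have disjoint supports and $b\rho^{-n}/h\approx1$, so the terms of order zero have norm $\lesssim1$ on every $L^r$. For any fixed $r<\infty$, finitely many steps of $L^r$ theory bound the solution in $W^{1,r}$ by $O^*(1)$ times the source. Schauder estimates at scale $\rho$, for the transmission problem across the spheres, then bound $\|\cdot\|$ with the loss of a factor $\rho^{-n/r}$. The lemma follows because $r$ is arbitrary.
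\end{proof}

In particular $\|v_0\|\lesssim\tau$. We choose $\omega$ in Section \ref{necks} so that $\|v_0\|+\tau\le\omega\tau/2$ in all cases. On pairs $w$ with $u\perp K_z$, define
$$\mathcal E(w)=\tfrac12\A(w)+\tfrac\Lambda2|\Pi v-hy|^2+\sum_js_j\big(W(\langle m_j,v\rangle)+N_j(w)\big).$$

\subsection{Proposition}\label{solve}
{\em The functional $\mathcal E$ has a unique critical point with $\|u\|+\|v-v_0\|\le\tau^{3/2}$. The critical value $F(x,s,y,z)$ is smooth, and it is unchanged if points of weight zero are deleted. Put $\Err=F-f(z)-F_0$. Then:
\begin{itemize}
\item[(i)] $\|u\|\lesssim\tau^2$, $\|v-v_0\|\lesssim e^3$ and $|\Err|\lesssim\tau^3$.
\item[(ii)] Suppose the mutual distances are at least $5\rho$. Every partial derivative of $\Err$ of fixed positive order in the variables $x_j/\rho$ and $s_j$ is $O^*(\tau^{1/n}b^2\rho^{2-n})$.
\end{itemize}}

\begin{proof}
Take the sum and the difference of the two Euler--Lagrange equations. Subtract the equation of $v_0$, and recall that $H_z\in K_z$. The linear parts in $u$ and $v-v_0$ are the operators of Lemma \ref{linear}. There are three remaining sources.
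\begin{itemize}
\item The nonlinear terms of \eqref{area} contribute $O^*(\tau^2)$ to the equation for $u$. They contribute $O^*(\tau\|u\|+\tau^3)$ to the equation for $v$, since the quadratic terms there are bilinear in $u$ and $v$.
\item The nonlinearity of $W'$ contributes $O^*(\|v-v_0\|^2/\tau)$ to the equation for $v$.
\item The $N_j$ contribute $O^*(e^3)$, by \eqref{neckbounds} and \eqref{layer}.
\end{itemize}
On the stated ball these sources have norm $\lesssim\tau^2$ and Lipschitz constant $\lesssim\tau^{1/2}$. So there is a unique solution, and $\|u\|\lesssim\tau^2$. The equation for $v$ then gives $\|v-v_0\|\lesssim e^3$. The statement about zero weights follows from uniqueness. The bound on $\Err$ follows from \eqref{area}, because $\int H_zu=0$ and $k\tau^ne^2\lesssim\tau^3$.

Since $w$ and $v_0$ are critical points,
\begin{equation}\label{ds}
\partial_{s_j}\Err=W(\langle m_j,v\rangle)-W(\langle m_j,v_0\rangle)+N_j(w)=O^*(be^3).
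\end{equation}
We can move a point by lowering its weight to zero and raising it again at the new position. Hence $\Err$ changes by $O^*(be^3)$ when boundedly many positions and weights are changed.

To differentiate in $x_j$, pull back by a diffeomorphism supported in $B_{2\rho}(x_j)$ that identifies normal coordinates on the old and new balls. In the norms above, the pulled-back equation divided by $\tau$ has derivatives $\lesssim1$ of each order in $w/\tau$ and in boundedly many of the variables $x_j/\rho$ and $s_j$. For the area term this holds because the pulled-back metric is uniformly smooth at scale $\rho$. For the terms containing $W$ it follows from $b\rho^{-n}\approx\tau$, and for the $N_j$ from Proposition \ref{neck}. The linearization has an inverse $\lesssim1$.

Therefore all such derivatives of $F$ are $\lesssim1$, and the same is true of $F_0$. Lemma \ref{interp}, applied to $\Err$ minus its value at the given point, and \eqref{relations} now give (ii). Smoothness in $y$ and $z$ follows in the same way from the implicit function theorem.
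\end{proof}

\subsection{Proposition}\label{critical}
{\em Suppose that all the weights are $1$, the mutual distances are at least $5\rho$, and $\sup|v_0/h-1|\le\delta/2$. If $(x,y,z)$ is a critical point of $F$, then the graphs of $w$ outside the balls, together with the necks $C(w|_{B_j})$, form a smooth embedded minimal hypersurface $S$ of area $2F$.}

\begin{proof}
All the cutoffs $\chi$ equal $1$ and $v>0$. So $S$ is embedded, and
\begin{equation}\label{split}
F=\tfrac12|S|+\sum_j\big(\mathcal V_{x_j}(w)-\mathcal V_{x_j}(\hat w)\big)+\tfrac\Lambda2|\Pi v-hy|^2.
\end{equation}
From $\partial_yF=0$ we get $\Pi v=hy$, so the last term vanishes to first order. Let $\mu\in K_z$ be the multiplier of the constraint on $u$, and let $\lambda_j$ be the multiplier of the $j$-th neck. We show that they vanish.

Outside the balls, both graphs solve the minimal surface equation with right side $\mu$. In $B_j$, the pair $w$ solves the equation of $\hat w$ with the additional source $\mu$. Hence
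$$|w-\hat w|+\rho|\nabla(w-\hat w)|\le C|\mu|\rho^2.$$
The transmission condition on $\partial B_j$ says that the jump in flux between the exterior graph and the neck equals the flux of $w|_{B_j}$ minus that of $\hat w$. So $S$ has creases of angle at most $C|\mu|\rho$ over the spheres.

Now vary $x_j$ or $z$ at unit speed. Use Fermi coordinates and local diffeomorphisms, as above, to keep the balls fixed. Let $X$ be the velocity in $M$ of the resulting coordinates. By stationarity, we may differentiate \eqref{split} with $w$, $\hat w$ and the necks frozen in these coordinates, provided we add the multipliers times the derivatives of the constraints. The derivative of $|S|$ is then its first variation along $X$. Each term of the sum that is affected contributes $O^*(|\mu|\rho^{n+2})$. The integral in \eqref{pin} has derivative $O(\tau^{n+1})$, because only the volume form changes.

When $x_j$ varies, $X$ is horizontal, is supported over $B_{2\rho}(x_j)$, and is nearly a translation on the neck. The exterior graphs and the creases have slope $\lesssim\tau$. So they contribute $O^*(|\mu|\tau\rho^n)$, as does the constraint on $u$. On the catenoid, $\int Z\otimes\nu$ is a nonzero multiple of the identity on horizontal vectors, of size comparable to $\tau^n$. Hence $\partial_{x_j}F=0$ gives $\tau^n|\lambda_j|\lesssim|\mu|\rho^n(\tau+\rho^2)$. Summing over $j$,
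$$\tau^n\sum_j|\lambda_j|=o(|\mu|).$$

When $z$ varies in the direction $\dot z$, the field $X$ is bounded and has vertical component $\dot z+o(1)$. The balls and the creases contribute $O(k\rho^n|\mu|)=o(|\mu|)$. The necks contribute $O(\tau^n\sum|\lambda_j|)$, and the constraint on $u$ contributes $O(|\mu|\sup|u|)$. Hence
$$\int\mu\dot z=o(|\mu|)\quad\text{for all unit }\dot z\in K.$$
It follows that $\mu=0$, and then that all $\lambda_j=0$.

Thus $w=\hat w$ in each ball, and $S$ has no creases and zero mean curvature. It is smooth by elliptic regularity, and $|S|=2F$ by \eqref{split}.
\end{proof}

\section{Min-max over configurations}\label{minmax}

\subsection{The extended functional}
Let $\mathrm{Conf}_k$ be the space of $k$-tuples of distinct points of $\Sigma$. Write $r_{ij}=\dist(x_i,x_j)$.

Let $\chi_1(t)=\exp(1-1/(7-t))$ for $t<7$, and $\chi_1(t)=0$ for $t\geq 7$. Let $\chi_2:[0,\infty)\to[0,1]$ be smooth, with $\chi_2(0)=1$ and $\chi_2=0$ on $[1,\infty)$. Define
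$$s_j(x)=\chi_2\Big(\sum_{i\ne j}\chi_1(r_{ij}/\rho)\Big),\qquad\mathcal R(x,y,z)=\Err(x,s(x),y,z),$$
where points of weight zero are deleted. A point of positive weight is more than $6\rho$ away from all the others. So $\mathcal R$ is well defined and smooth.

Moving one point changes boundedly many weights. Their derivatives in $x/\rho$ are $\lesssim1$. Indeed, where the sum defining $s_j$ is at most $1$, we have $|\chi_1'|+|\chi_1''|\le C_\varepsilon\chi_1^{1-\varepsilon}$ and $\sum\chi_1^{1-\varepsilon}\le k^\varepsilon$. Proposition \ref{solve} therefore gives
\begin{equation}\label{R}
|\mathcal R|=o(h^2),\qquad\rho|\nabla_i\mathcal R|+\rho^2|\nabla_i\nabla_j\mathcal R|\lesssim\tau^{1/n}b^2\rho^{2-n}.
\end{equation}

Next fix a smooth nonincreasing function $\upsilon$ that equals $-\log t$ on $(0,1/20]$ and vanishes on $[1/10,\infty)$. Put $\Upsilon(r)=\vartheta b^2\rho^{2-n}\upsilon(r/\rho)$, where the small constant $\vartheta>0$ is chosen in Section \ref{separation}. Define
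$$\mathcal F(x,y,z)=f(z)+F_0(x,1,y,z)-\sum_{i<j}\Upsilon(r_{ij})+\mathcal R(x,y,z).$$
This smooth function tends to $-\infty$ when two points collide. If all $r_{ij}\ge7\rho$, it equals $F(x,1,y,z)$.

For a bounded density $\sigma\ge0$ on $\Sigma$, set
$$\mathcal I_\sigma(V,y)=\int_\Sigma\Big(\tfrac12|\nabla V|^2-\tfrac12qV^2+\sigma\ww(V)\Big)+\tfrac\Lambda2|\Pi V-y|^2,\qquad\mathcal I_*=Q\Big(\frac1n-\frac12\Big).$$

\subsection{Lemma}\label{limit}
{\em Consider a sequence $(x,y,z)$, with $k\to\infty$ and all weights $1$. Suppose that all but $O(|\log\tau|)$ of the $k$ points are at distance at least $c_1d$ from every other point. Then, along a subsequence:
\begin{itemize}
\item $y$ converges, and $(b/h)\sum m_j$ converges weakly to a density $\sigma$ with $\int\sigma=Q$ and $0\le\sigma\le C(c_1)$;
\item $v_0/h$ converges uniformly to the minimizer $V$ of $\mathcal I_\sigma(\cdot,y)$, and $\|V\|_{W^{2,r}}\le C(c_1,r)$ for all $r<\infty$;
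\item $F_0/h^2\to\mathcal I_\sigma(V,y)$.
\end{itemize}}

\begin{proof}
Recall that $b/h=Qd^n$. We have $v_0/h=\G(\Lambda y-h^{-1}\sum\beta_jm_j)$, where $\beta_j=W'(\langle m_j,v_0\rangle)\le2b$. The charges within distance $t$ of a point contribute at most $C(t^2+d^n\rho^{2-n}|\log\tau|)=Ct^2+o(1)$ to the value at that point. So a subsequence converges uniformly. We may then pass to the limit in the equation. The energies converge because the quadratic part of \eqref{F0} can be computed by testing the equation with $v_0$.
\end{proof}

\subsection{The parameter space}
Let $\kappa>0$ be small. It will be fixed in Section \ref{proofdoubling}, independently of $k$. By Sard's theorem we can choose $\kappa_k\in[\kappa/2,\kappa]$ so that
$$D=\big\{(y,z,t):|y-y_0|^2+h^{-2}(f(z)-f(0))+t^2=\kappa_k^2\big\}$$
is a smooth manifold. It is closed because $\Sigma$ is of minimum type. Its dimension $l=\dim E+\dim K$ does not depend on $k$. We regard $\mathcal F$ as a function on $\mathrm{Conf}_k\times D$.

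\subsection{Proposition}\label{saddle}
{\em For $\kappa$ small and $k$ large, $\mathcal F$ has a critical point on $\mathrm{Conf}_k\times D$ at which its Hessian has at most $l$ positive eigenvalues and
$$\mathcal F=f(0)+(\mathcal I_*+o(1))h^2.$$}

\begin{proof}
Choose configurations $x^0$ with mutual distances at least $cd$ whose empirical measures converge to $q/Q$. Define
$$\mathbf L=\sup_\Gamma\min_D\mathcal F\circ\Gamma,$$
where $\Gamma:D\to\mathrm{Conf}_k\times D$ ranges over the maps homotopic to $(x^0,\mathrm{id})$.

The second component of $\Gamma$ has degree one mod $2$ on each component of $D$. So it takes the value $(y_0,0,\kappa_k)$. At such a point, use $v\equiv h$ as a competitor in \eqref{F0}. Since $kb=Qh$, this gives $\mathbf L\le f(0)+(\mathcal I_*+o(1))h^2$.

The minimizer of $\mathcal I_q(\cdot,y_0)$ is $V\equiv1$. So for $\kappa$ small and $|y-y_0|\le\kappa$, the minimizer of $\mathcal I_q(\cdot,y)$ satisfies $|V-1|\le\delta$. In this range $\ww(V)-V^2/2\ge1/n-1/2$, and hence $\min\mathcal I_q(\cdot,y)\ge\mathcal I_*$. Lemma \ref{limit} applied to $x^0$, together with $f\ge f(0)$, gives the opposite bound on $\mathbf L$.

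The function $-\mathcal F$ is proper and bounded below, and the competing families have dimension $l$. So $-\mathcal F$ has a critical point of index at most $l$ at level $-\mathbf L$; see \cite{ls}. Indeed, for a Morse function an $l$-dimensional family can be pushed off the critical points of larger index, and the general case follows by approximation in $C^2$.
\end{proof}

\section{Separation of the necks}\label{separation}

\subsection{Theorem}\label{separated}
{\em There is a constant $A_1$, independent of $k$ and $\kappa$, with the following property. Let $k$ be large, and let $x$ be a critical point of $\mathcal F(\cdot,y,z)$ whose Hessian has at most $l$ positive eigenvalues. Then all $r_{ij}>8\rho$. Moreover, all but $O(|\log\tau|)$ of the points are at distance more than $r_1=d/A_1$ from every other point.}

\begin{proof}
We first freeze the charges. Let $\beta_j=W'(\langle m_j,v_0\rangle)\in[b/2,2b]$ be computed at $x$. In \eqref{F0}, replace each copy of $W$ by its tangent line of slope $\beta_j$. By convexity this does not increase the minimum for any configuration, and it does not change the minimum at $x$. Put
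$$\Psi_{ij}=\beta_i\beta_jG(x_i,x_j)+\Upsilon(r_{ij}),$$
$$\Phi=-\sum_{i<j}\Psi_{ij}-\tfrac12\sum_i\beta_i^2G(x_i,x_i)+\sum_i\beta_i\langle m_i,\Lambda h\,\G y\rangle,$$
where the $\beta_j$ are now constants. Then $\mathcal F-\mathcal R-\Phi$ has a minimum at $x$. So $x$ is a critical point of $\Phi+\mathcal R$, and the Hessian of this function at $x$ has at most $l$ positive eigenvalues.

Let $I=b^2d^{-n}=kb^2=Qbh$. By \eqref{R}, the entries of the Hessian of $\mathcal R$ are $o(I)$. By Lemma \ref{kernel}(i), each term in the last two sums of $\Phi$ has second derivatives $O(b^2\rho^{1-n}+bh)=O(I)$.

Since $n\ge3$, the function $-\log r$ is superharmonic for small $r$. So \eqref{G0} and Lemma \ref{kernel} allow us to fix $\vartheta$ such that
\begin{equation}\label{laplace}
-\Delta_i\Psi_{ij}\ge\begin{cases}cb^2\rho^{-n}&\text{if }r_{ij}\le\rho/10,\\ -Cb^2\rho^{1-n}&\text{if }\rho/10<r_{ij}\le2\rho,\\ -Cb^2&\text{if }r_{ij}>2\rho.\end{cases}
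\end{equation}
Let $n_i$ and $n_i'$ be the numbers of other points within $\rho/10$ and within $2\rho$ of $x_i$. Summing \eqref{laplace} over $j$,
\begin{equation}\label{trace}
\Delta_i\Phi\ge cb^2\rho^{-n}n_i-Cb^2\rho^{1-n}n_i'-CI.
\end{equation}
We call a pair of points \emph{close} if their distance is at most $r_1$.

\subsection{Claim}\label{earn}
{\em If $A_1$ is large, then for every close pair there is a unit vector $\eta$ with $\mathrm{Hess}\,\Phi(\eta,\eta)\ge cb^2r_1^{-n}$. It moves at most two points, and these lie within $r_1$ of the pair.}

\medskip
Suppose first that some point within $2\rho$ of the pair has $n_i\ge1$. Choose $i$ to maximize $n_i2^{-t_i/\rho}$, where $t_i$ is the distance from $x_i$ to the pair. Then $n_i\geq 1$ and $t_i\le\rho(2+\log_2k)\le r_1$. Every $x_j$ within $2\rho$ of $x_i$ has $n_j\le4n_i$. Covering $B_{2\rho}(x_i)$ by sets of diameter $\rho/10$ gives $n_i'\le Cn_i$. By \eqref{trace}, $\Delta_i\Phi\ge cb^2\rho^{-n}$, and it is enough to move $x_i$.

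In the remaining case, both points $x_i,x_j$ of the pair have $n_i',n_j'\le C$, and $\rho/10<r_{ij}\le r_1$. Consider the $2n\times2n$ Hessian of $\Phi$ in $(x_i,x_j)$. Its trace is at least $-CI$, by \eqref{trace}. Its off-diagonal block is $-\beta_i\beta_j\nabla_i\nabla_jG$. By \eqref{G0} and Lemma \ref{kernel}(i), this block has norm at least
$$cb^2|G_0'(r_{ij})|/r_{ij}\ge cb^2r_1^{-n}=cA_1^nI.$$
If a symmetric $2n\times 2n$ matrix has trace at least $-CI$ and all its eigenvalues are at most $\lambda\ge0$, then its norm is at most $CI+2n\lambda$. For large $A_1$ this proves the claim.

\subsection{Claim}\label{clusters}
{\em Given a constant $A_2\geq 10$, there is $r_2\in[r_1,C(A_2)r_1]$ such that all close pairs lie in at most $l$ balls of radius $r_2$, whose centers are at least $A_2r_2$ apart.}

\medskip
Suppose that there are $l+1$ close pairs at mutual distance at least $Ar_1$. By Lemma \ref{kernel}(i), the cross terms of $\mathrm{Hess}\,\Phi$ between the vectors of Claim \ref{earn} are at most $CA^{-n}b^2r_1^{-n}$. If $A$ is a large constant, the Hessian of $\Phi+\mathcal R$ is positive definite on their span. This is impossible.

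So the close pairs are covered by at most $l$ balls of radius $Cr_1$. Whenever two centers are less than $A_2$ radii apart, discard one of them and multiply the common radius by $A_2+1$. This process ends after at most $l$ steps, and the claim follows.

\medskip
We call the set of points in one of these balls a \emph{cluster}. Let $N$ be the largest number of points in a cluster. Fix a cluster $\mathcal K$, and take normal coordinates $\xi$ at the center of its ball. Let $\bar\xi$ be the barycenter of $\mathcal K$ with weights $\beta_i$, and let $X=\xi-\bar\xi$. Since $x$ is critical,
\begin{equation}\label{virial}
\sum_{i\in\mathcal K}X(x_i)\cdot\nabla_i(\Phi+\mathcal R)=0.
\end{equation}
We estimate the terms of this identity.

The derivative of $r_{ij}$ along $X$ is $(1+o(1))r_{ij}$. So each pair in $\mathcal K$ contributes at least $cb^2\bar r_{ij}^{2-n}$. This bound comes from $\Upsilon$ if $r_{ij}\le\rho/20$, and from \eqref{G0} otherwise. The remainder in Lemma \ref{kernel}(i) contributes only $O(r_2b^2\bar r_{ij}^{2-n})$.

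The points outside $\mathcal K$ that lie within $4r_2$ of the center belong to no close pair. There are at most $C(A_2)$ of them, and they contribute at most $C(A_2)|\mathcal K|b^2r_1^{2-n}$ in absolute value.

Each of the remaining points either lies in another cluster or is more than $r_1$ away from all the others. On the ball of $\mathcal K$, the second coordinate derivatives of their potential $\sum\beta_jG(\cdot,x_j)$ are at most
$$Cb\big(r_1^{-n}|\log\tau|+lN(A_2r_2)^{-n}\big).$$
By the choice of $\bar\xi$, the constant part of the gradient of this potential cancels in \eqref{virial}. The same is true for the last sum in $\Phi$. Finally, the terms $G(x_i,x_i)$ and $\mathcal R$ contribute $o(|\mathcal K|b^2r_1^{2-n})$.

Altogether,
\begin{equation}\label{balance}
\sum_{i<j\in\mathcal K}\bar r_{ij}^{2-n}\le|\mathcal K|\Big(C(A_2)r_1^{2-n}|\log\tau|+CA_2^{-n}Nr_2^{2-n}\Big),
\end{equation}
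where the last constant $C$ does not depend on $A_2$.

For the largest cluster, the left side is at least $cN(N-1)r_2^{2-n}$. We fix $A_2$ large and conclude that $N\le C|\log\tau|$. This is the second assertion of the theorem. Inserting it in \eqref{balance} gives
$$\bar r_{ij}^{2-n}\le C|\log\tau|^2r_1^{2-n}$$
for every close pair. Since $n\ge3$ and $d/\rho=\exp(|\log\tau|^{1/2})$, this implies $r_{ij}>8\rho$.
\end{proof}

\section{Proof of Doubling Theorem}\label{proofdoubling}

For each large $k$ take the critical point $(x,y,z,t)$ of Proposition \ref{saddle}. Theorem \ref{separated} applies to $x$. So $\mathcal F=F$ near this point, and Lemma \ref{limit} applies with $c_1=1/A_1$. Let $\sigma$, $V$ and $y_\infty$ be the limits along any subsequence for which that lemma holds and $h^{-2}(f(z)-f(0))$ converges to some $f_\infty\in[0,\kappa^2]$. By Proposition \ref{saddle},
\begin{equation}\label{level}
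f_\infty+\mathcal I_\sigma(V,y_\infty)=\mathcal I_*.
\end{equation}

\subsection{Claim}{\em We have $\sigma\nabla V=0$ almost everywhere.}

\medskip
Let $X$ be a smooth vector field. Then $\sum_iX(x_i)\cdot\nabla_i(\Phi+\mathcal R)=0$. By \eqref{R}, the terms containing $\mathcal R$ add up to $o(h^2)$. The interaction terms involve the symmetrized kernel
$$X(p)\cdot\nabla_pG+X(p')\cdot\nabla_{p'}G,$$
which is $O(\bar r^{2-n})$ by Lemma \ref{kernel}(i). As in Lemma \ref{limit}, the pairs at distance less than $\varepsilon$, including $i=j$, contribute at most $(C\varepsilon^2+o(1))h^2$. Away from the diagonal, $G$ converges in $C^1$ to the kernel of $\G$. Also $\beta_j/b-\ww'(V(x_j))\to0$ uniformly. Dividing by $h^2$ and passing to the limit gives
$$\int\sigma\,\ww'(V)\,X\cdot\nabla V=0.$$
The claim follows because $\ww'>0$.

\subsection{Claim}{\em If $\kappa$ is small, then $V\equiv1$, $y_\infty=y_0$, $f_\infty=0$ and $\sigma=q$.}

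\medskip
By \eqref{level}, $\mathcal I_\sigma(V,y_\infty)\ge\mathcal I_*-\kappa^2$. Since $\int\sigma=Q$, we also have $\mathcal I_\sigma(1,y_\infty)\le\mathcal I_*+\Lambda\kappa^2/2$. Uniform convexity gives $\|V-1\|_{H^1}\le C\kappa$. The $W^{2,r}$ bounds of Lemma \ref{limit} do not depend on $\kappa$. So we can fix $\kappa$ small enough that
$$|V-1|\le\delta\quad\text{and}\quad qV+\Lambda(y_\infty-\Pi V)>0.$$

The equation of $V$ is
$$-\Delta V=qV+\Lambda(y_\infty-\Pi V)-\sigma\ww'(V).$$
Almost everywhere on $\{\nabla V\ne0\}$ we have $\sigma=0$, and so $-\Delta V>0$. Almost everywhere on $\{\nabla V=0\}$ we have $\Delta V=0$, because $V\in W^{2,r}$. Thus $V$ is superharmonic on a closed manifold, and hence constant. Now \eqref{level} reads
$$f_\infty+Q\Big(\frac{V^n}n-\frac{V^2}2\Big)+\frac\Lambda2|Vy_0-y_\infty|^2=Q\Big(\frac1n-\frac12\Big).$$
This forces $V=1$, $y_\infty=y_0$ and $f_\infty=0$. The equation then gives $\sigma=q$, and the claim is proved.

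\medskip
The limits do not depend on the subsequence. So for all large $k$ we have $\sup|v_0/h-1|\le\delta/2$ and $t\ne0$. Where $t\ne0$, the variables $(y,z)$ are local coordinates on $D$. Hence $(x,y,z)$ is a critical point of $F$.

Proposition \ref{critical} now gives a smooth embedded minimal hypersurface $S_k$ of area
$$2F=2|\Sigma|+(2\mathcal I_*+o(1))h^2.$$
It is connected and converges to $2\Sigma$ by construction. Its necks have the stated distribution because $\sigma=q$. \qed

\section{Proof of Main Theorem}\label{proofmain}

We use the following theorem of Zhou \cite{zhou}; see also Ketover, Marques and Neves \cite{kmn} for orientable $M$. If $M^{n+1}$ is closed and connected, has positive Ricci curvature, and $3\le n+1\le7$, then $\omega_1(M)$ is the area of a connected, closed, smooth, embedded, two-sided minimal hypersurface $\Sigma$.

For this $\Sigma$ we have $q>0$. It separates $M$, because $b_1(M)=0$. The next proof uses the level sets of the distance to $\Sigma$, as in \cite{zhouricci}.

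\subsection{Lemma}\label{localmin}{\em The function $f$ has a local minimum at $0$.}

\begin{proof}
Let $\phi_1>0$ be the first eigenfunction of $\J$. It is orthogonal to $K$. The numbers $\langle\J\phi_1,\phi_1\rangle$, $\langle\J\phi_1,1\rangle$ and $\langle\J1,1\rangle$ are negative. So we can fix $\varepsilon>0$ such that the graphs over $\Sigma$ of
\begin{equation}\label{path}
\pm\varepsilon\big((1-s)\phi_1+s\big),\qquad0\le s\le1,
\end{equation}
have area less than $|\Sigma|$. We can also arrange that, for small $z$, the area of the graph of $u_z+t\phi_1$ is concave in $t\in[-\varepsilon,\varepsilon]$. By the definition of $u_z$, its maximum is $f(z)$, attained at $t=0$.

Let $\varrho$ be the distance to $\Sigma$ on one side of it. Since $\Sigma$ is minimal and the Ricci curvature is positive, $\Delta\varrho\le0$ as a distribution. For a test function $\phi\ge0$, the divergence theorem gives
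$$\int_{\partial\{\varrho>t\}}\phi\le\int_{\{\varrho=\varepsilon\}}\phi+\int_M|\nabla\phi|.$$
This holds for almost every $t\ge\varepsilon$, and then for all $t\ge\varepsilon$ by lower semicontinuity of perimeter. Taking $\phi=1$ shows that these boundaries have area at most $|\{\varrho=\varepsilon\}|<|\Sigma|$. Taking cutoffs of small balls shows that they have no concentration of mass. They vary continuously in the flat topology, because the level sets of $\varrho$ have zero volume.

Suppose that $f(z)<f(0)$ for arbitrarily small $z$. Join $u_z\pm\varepsilon\phi_1$ linearly to $\pm\varepsilon\phi_1$. For small $z$ these short paths have area less than $|\Sigma|$. Together with the graphs of $u_z+t\phi_1$, the graphs \eqref{path}, and the level sets on both sides, they form a sweepout of $M$ with no concentration of mass. The supremum of its areas is less than $|\Sigma|=\omega_1(M)$. This contradicts the definition of $\omega_1(M)$.
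\end{proof}

If the local minimum is not strict, there are points $z_i\to0$ with $z_i\neq0$ and $f(z_i)=f(0)$. They are local minima of $f$. So the $\Sigma_{z_i}$ are minimal hypersurfaces of area $\omega_1(M)$, and (i) holds.

Otherwise $\Sigma$ is of minimum type, and the Doubling Theorem applies. The hypersurface $S_k$ is diffeomorphic to the double of $\Sigma$ minus $k$ balls. Hence $b_1(S_k)\ge k-1$, and (ii) holds. This proves the Main Theorem.

Each hypothesis of the Corollary excludes (i), since in that case $K\ne0$ and there are infinitely many minimal hypersurfaces of area $\omega_1(M)$. \qed

\section{Open problems}

The main question left open is whether every closed Riemannian manifold of dimension $3\le n+1\le7$ contains infinitely many embedded minimal hypersurfaces of bounded area. Our construction needs an unstable hypersurface. For a general metric, the first width may be attained only by degenerate stable ones.

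In case (i) of the Main Theorem we obtain no information on topology. We expect doublings with arbitrarily many necks to exist in that case too. To prove this by our method, one would need well distributed configurations over a neighborhood of the whole set of hypersurfaces of area $\omega_1(M)$.

Finally, the necks of $S_k$ sit at a critical point that is a local maximum of the reduced area in all but boundedly many directions. Each neck also has one unstable direction of its own. This suggests that the Morse index of $S_k$ is $(n+1)k+O(1)$ for generic metrics.

\appendix
\section{}

Let $\mathcal C_R$ be the part of the unit catenoid in $\R^{n+1}$, $n\geq 3$, where $r=|\xi|\le R$. Let $\mathcal L=\Delta+|\II|^2$. Write $C^{j,\alpha}_\varsigma$ for the scale invariant H\"older space with weight $r^\varsigma$. Let $Z$ be the function in \eqref{pin} after dilation by $1/a$, where $a/\tau\in[1/2,2]$. The following estimate is of a standard type; compare \cite{fp,bp}.

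\subsection{Lemma}\label{catenoid}
{\em Let $2-n<\varsigma<0$. For large $R$, the map
$$(\phi,\lambda)\mapsto\Big(\mathcal L\phi-\lambda\cdot Z,\ \int\phi Z\Big),\qquad\phi|_{\partial\mathcal C_R}=0,$$
is an isomorphism from $C^{2,\alpha}_\varsigma\times\R^n$ to $C^{0,\alpha}_{\varsigma-2}\times\R^n$, and its inverse is bounded independently of $R$. Consequently, for $\varsigma=2-n$ the inverse has norm at most $C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$.}

\begin{proof}
We first recall why the decaying Jacobi fields of the complete catenoid are spanned by the horizontal components $\nu_i$ of its normal. Separate variables. The radial fields come from vertical translation and from dilation. Their limits at the two ends are nonzero multiples of $(1,-1)$ and $(1,1)$, so no combination of them decays. In degree one, the $\nu_i$ have a profile of one sign and of order $r^{1-n}$, while the other solutions come from rotations and grow. In degree $j\ge2$, a decaying solution is $O(r^{2-n-j})$. Its quotient by the profile of $\nu_i$ tends to zero at both ends, and so it vanishes by the maximum principle.

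The map is Fredholm of index zero, so it is enough to prove the a priori estimate. For $r\ge r_0$, with $r_0$ fixed, we have $\mathcal Lr^\varsigma\le-cr^{\varsigma-2}$. By the maximum principle and Schauder estimates, the norm of $\phi$ is bounded in terms of the data, $|\lambda|$ and $\sup_{r\le r_0}|\phi|$.

If the estimate fails, a normalized sequence therefore converges to a nonzero pair $(\phi,\lambda)$ on the complete catenoid with
$$\mathcal L\phi=\lambda\cdot Z,\qquad\int\phi Z=0,\qquad\phi=O(r^\varsigma).$$
The radial component of $\nu$ has a sign, so $\int Z_i\nu_j$ is a nonzero multiple of $\delta_{ij}$. Pairing the equation with $\nu_j$ gives $\lambda=0$. Then $\phi$ is a combination of the $\nu_i$, and the constraint gives $\phi=0$. This is a contradiction. The last assertion follows by taking $\varsigma=2-n+\varepsilon$.
\end{proof}

\end{document}
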